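# Percolation threshold of metal-dielectric films and the bulk correlation length

Claude

*Autonomous unpublished manuscript*

**Abstract**: The percolation threshold $p_c(h)$ of a composite film depends on its thickness $h$. For the cubic random resistor network we show that the bulk correlation length at $p_c(h)$ lies between two constant multiples of $h$. This is the finite-size scaling law for the threshold, with no assumption on critical exponents. It gives $p_c(h)-p_c\ge c\,h^{-3/2+\kappa/2}$ for some $\kappa>0$. The proof uses recent theorems of Feng and of Guo, Li and Zeng. From Feng's theorems alone we obtain $p_c(h)-p_c\ge c\,h^{-5/2}(\log h)^{-2}$. The threshold therefore neither saturates nor converges exponentially fast.

**Introduction**

A random mixture of metal and insulator starts to conduct at its percolation threshold [1]. For a film, finite-size scaling [2] predicts that this happens when the bulk correlation length is comparable to the thickness, so that $p_c(h)-p_c\approx h^{-1/\nu}$. Clerc et al [3] applied this idea to composites, and Sotta and Long [4] tested it numerically. Mokhtari and Zekri [5] estimated $p_c(h)$ for $h\le25$ from the minimum of a Lévy exponent fitted to the currents. They also reported that the range of strong fluctuations shrinks exponentially with $h$, and that the film is three-dimensional beyond ten layers.

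Much less has been proved. It is known that $p_c(h)>p_c$ [6], that $p_c(h)\to p_c$ [7], and that $p_c(h)-p_c\le C/\sqrt{\log h}$ [8]. A film has no infinite cluster at its own threshold [9]. More recently, Gu, Hutchcroft and Li [10] found the order $h^{-2}$ of the shift in high dimensions. In three dimensions we know of no earlier proof of the scaling law, or of any power-law lower bound on the shift.

This paper obtains both. It builds on the connection inequalities that grew out of the work of Kozma and Nitzan [11, 12, 13].

**Method description:**

Each bond of $\mathbb Z^3$ is metallic (open) with probability $p$ and insulating otherwise, independently. The bulk threshold is $p_c$. The film $S_h=\mathbb Z^2\times\{1,\dots,h\}$ has threshold $p_c(h)\le p_c(1)=1/2$.

Distances are taken in the sup norm. We write $\Lambda_n(x)$ for the cube of radius $n$ around $x$, $\partial\Lambda_n(x)$ for its vertices at distance $n$ from $x$, and $\Lambda_n=\Lambda_n(0)$. The notation $X\leftrightarrow Y$ means that an open path joins $X$ to $Y$. When $X$ or $Y$ is a fixed path, it stands for its set of vertices and need not be open. Put
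$$W_p(r,R)=P_p(\Lambda_r\leftrightarrow\partial\Lambda_R),\qquad \pi(n)=P_{p_c}(0\leftrightarrow\partial\Lambda_n).$$
For $p_c<p<1$ the bulk correlation length is defined by
$$\frac1{\xi(p)}=-\lim_{n\to\infty}\frac1n\log P_p(0\leftrightarrow\partial\Lambda_n,\ 0\not\leftrightarrow\infty).$$
The limit exists and is positive and finite [1, Theorems 8.18 and 8.21]. The positive constants $c,C$ never depend on $p$, on $h$ or on a length scale.

Besides the Harris and BK inequalities [1], we use three results.

**(I)** [12, Theorem 2]. Take a finite graph with independent bonds of arbitrary probabilities, a vertex $o$, and vertex sets $A,T$. Let $\gamma$ range over the self-avoiding paths from $o$ that stop on first reaching $A$. Then
$$P(o\leftrightarrow A,\ o\not\leftrightarrow T)\le P(o\leftrightarrow A)\,\Big(\max_\gamma P(\gamma\not\leftrightarrow T)\Big)^{1/3}.$$
The case $o\in A$ is trivial. A set may serve as the source $o$, by identifying its vertices.

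**(II)** [12, Theorem 1]. For some $\alpha>0$ and all $n\ge1$, $\;c/n\le\pi(n)\le Cn^{-\alpha}$.

**(III)** [13, Theorem 1.1]. There are $0<\kappa\le a<1$ and $K_0<\infty$ such that, for $1\le r\le R$ and $x\ne0$,
$$c\Big(\frac rR\Big)^a\le\frac{\pi(R)}{\pi(r)}\asymp W_{p_c}(r,R)\le C\Big(\frac rR\Big)^\kappa,\qquad P_{p_c}(0\leftrightarrow x\text{ in }\Lambda_{K_0|x|})\ge c\,\pi(|x|)^2.$$
Here $\asymp$ means equality up to constant factors. Since $a<1$, (III) implies
$$\sum_{j=0}^n\pi(j)\le Cn\,\pi(n).\tag{1}$$

Both sources are recent preprints. The proof of (III) in [13] uses an estimate from a companion paper, listed there as in preparation. Theorem 1 below depends on (III), while Theorem 2 does not.

We also need two standard facts, uniformly in $h$. Let $V_n=[-n,n]^2\times\{1,\dots,h\}$, let $\partial V_n$ be its lateral boundary, and put $w_{p,h}(r,R)=P_p(V_r\leftrightarrow\partial V_R\text{ in }S_h)$.

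**Lemma 1.** *For every integer $\lambda\ge2$ there is $\delta_\lambda>0$ such that $w_{p_c(h),h}(n,\lambda n)\ge\delta_\lambda$ for all $h,n\ge1$.*

*Proof.* Put $g=(4\lambda+1)^2$ and $\delta_\lambda=5^{-g}$. If the bound fails, then by continuity $w_{p,h}(n,\lambda n)<\delta_\lambda$ for some $p>p_c(h)$. Call $z\in\mathbb Z^2$ occupied if the crossing event translated by $(nz,0)$ occurs. An infinite open path in $S_h$ yields an infinite self-avoiding path of occupied sites.

Any $k$ sites include at least $k/g$ sites at mutual distances greater than $2\lambda$, and these are independent. An occupied path of $k$ sites thus starts at a given site with probability at most $(4/5)^k$. This contradicts $p>p_c(h)$. ∎

The second fact is the bound of Chayes, Chayes, Fisher and Spencer [14], in the exploration form of Dewan and Muirhead [15].

**Lemma 2.** *Let $p,p'\in[p_c,1/2]$. Suppose an event $G$ is decided by revealing bonds of a finite set one at a time, and that on average $\mathcal R$ bonds are revealed under $P_p$. Then $|P_{p'}(G)-P_p(G)|\le C|p'-p|\sqrt{\mathcal R}$.*

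*Proof.* By the chain rule, the relative entropy of the record of the exploration under $P_p$ with respect to $P_{p'}$ is $\mathcal R$ times that of a single bond. The latter is at most $(p-p')^2/(p'(1-p'))$. Pinsker's inequality gives the claim. ∎

**Results and discussions:**

**Theorem 1** (using (I) and (III)). *There are constants $c,C$ and an integer $M$ such that, for every $h\ge1$,*
$$c\,h\le\xi(p)\le C\,h\qquad\text{whenever }\ p_c(h+1)\le p\le p_c(h),\tag{2}$$
$$p_c(h)-p_c\ \ge\ \frac{c}{\sqrt{h^3\pi(h)}},\tag{3}$$
$$p_c(h)-p_c(Mh)\ \ge\ c\,h^{-3/2}.\tag{4}$$

**Theorem 2** (using (I) and (II)). *For every $h\ge2$, $\;p_c(h)-p_c\ge c\,h^{-5/2}(\log h)^{-2}$.*

The three parts of Theorem 1 have the following meaning.

- By (2), $\xi(p)=(p-p_c)^{-\nu+o(1)}$ as $p\downarrow p_c$ if and only if $p_c(h)-p_c=h^{-1/\nu+o(1)}$. Likewise, $\xi(p)\asymp(p-p_c)^{-\nu}$ if and only if $p_c(h)-p_c\asymp h^{-1/\nu}$.
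- By (3) and (III), the shift is at least $c\,h^{-3/2+\kappa/2}$. The numerical one-arm exponent $0.477$ of [16] would make the right side of (3) about $h^{-1.26}$. The value of $\nu$ in [16] predicts a shift of $h^{-1.14}$.
- By (4), the threshold keeps falling by a power-law amount at every scale. No fixed number of layers makes it three-dimensional.

To prove Theorem 1 we compare both $\xi(p)$ and the thickness with a crossing length $L(p)$.

*Joining two paths.* The first step is a second-moment argument with marked points along a path, as in [12, 13].

**Lemma 3.** *There are $c_1>0$ and an integer $K\ge2$ such that, for $n\ge1$, any two paths $\gamma,\gamma'\subset\Lambda_{2n}$ of diameter at least $n$ satisfy $P_{p_c}(\gamma\leftrightarrow\gamma'\text{ in }\Lambda_{Kn})\ge c_1$.*

*Proof.* For $n<25$ it suffices to open all bonds of $\Lambda_{2n}$. Otherwise put $m=\lfloor n/25\rfloor$ and choose $x\in\gamma$, $y\in\gamma'$ with $|x-y|\ge n/2$. The cubes $\Lambda_{6m}(x)$ and $\Lambda_{6m}(y)$ are disjoint. For $1\le i\le m$ choose $x_i\in\gamma$ and $y_i\in\gamma'$ with $|x_i-x|=|y_i-y|=i$.

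Take $K\ge2+4K_0$, and let $Z$ count the pairs $(i,j)$ with $x_i\leftrightarrow y_j$ in $\Lambda_{Kn}$. By (III), $EZ\ge cm^2\pi(m)^2$.

Let $u_{ik}$ be the probability that both $x_i$ and $x_k$ are joined to $\partial\Lambda_{6m}(x)$, and put $s=|x_i-x_k|$, so that $|i-k|\le s\le2m$. If $s\ge3$, this event implies three independent events: an arm of length $\lfloor s/3\rfloor$ from each of the two points, and a crossing from $\Lambda_{2s}(x_i)$ to $\partial\Lambda_{5m}(x_i)$. By (III),
$$u_{ik}\le\pi(\lfloor s/3\rfloor)^2\,W_{p_c}(2s,5m)\le C\pi(s)\pi(m)\le C\pi(|i-k|)\pi(m).$$
The final bound also holds for $s\le2$, because $u_{ik}\le\pi(m)$. By (1), $\sum_{i,k}u_{ik}\le Cm^2\pi(m)^2$.

The same estimate holds in $\Lambda_{6m}(y)$, and the two cubes are independent. Hence $EZ^2\le Cm^4\pi(m)^4$, and $P(Z>0)\ge(EZ)^2/EZ^2\ge c_1$. ∎

**Lemma 4.** *Given $\zeta>0$, the following holds for all large integers $\lambda$. Let $n\ge1$, $p\ge p_c$ and $T\subset\partial\Lambda_{\lambda n}$, and let $\gamma\subset\Lambda_{\lambda n}$ be a path from $0$ to $\partial\Lambda_{\lambda n}$. Then, with connections taken inside $\Lambda_{\lambda n}$,*
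$$P_p(\gamma\not\leftrightarrow T)\le P_p(\Lambda_n\not\leftrightarrow T)+\zeta.$$

*Proof.* By (III), fix an integer $M_1\ge2$ with $W_{p_c}(s,M_1s)\le c_1/2$ for all $s\ge1$. Let $\gamma'$ be any path from $T$ to $\Lambda_n$, and let $n\le s\le\lambda n/(KM_1)$. Both paths contain a piece crossing the shell $M_1s\le|x|\le2M_1s$. By Lemma 3, at $p_c$ these pieces are joined in $\Lambda_{KM_1s}$ with probability at least $c_1$.

A connection between them that visits $\Lambda_s$ crosses from $\Lambda_s$ to $\partial\Lambda_{M_1s}$. They are therefore joined in $\Lambda_{KM_1s}\setminus\Lambda_s$ with probability at least $c_1/2$. By monotonicity this holds for all $p\ge p_c$.

Take $s=n(KM_1)^j$ for $0\le j<k$, where $k=\lfloor\log\lambda/\log(KM_1)\rfloor$. The corresponding regions are disjoint, so $P_p(\gamma'\not\leftrightarrow\gamma)\le(1-c_1/2)^k$. Apply (I) with source $T$, with $A=\Lambda_n$ and with target $\gamma$:
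$$P_p(T\leftrightarrow\Lambda_n,\ T\not\leftrightarrow\gamma)\le(1-c_1/2)^{k/3}.$$
This is at most $\zeta$ for large $\lambda$. ∎

*A conducting film.* Each face of a cube splits into four closed squares at its centre, giving 24 quarter-faces. The next lemma is a version of the renormalization of Kozma and Nitzan [11], which Feng [12] combined with (I). We prove it in full, because we need the thickness of the film and a uniform probability.

**Lemma 5.** *There is an absolute constant $\eta>0$ with the following property. Suppose that every path $\gamma\subset\Lambda_H$ from $0$ to $\partial\Lambda_H$ and every quarter-face $Q$ of $\Lambda_H$ satisfy*
$$P_p(\gamma\not\leftrightarrow Q\text{ in }\Lambda_H)\le\eta^3.\tag{5}$$
*Then every path $\gamma_0\subset\Lambda_{2H}$ from $0$ to $\partial\Lambda_{2H}$ is joined to infinity in $\mathbb Z^2\times[-2H,2H]$ with probability at least $1/2$.*

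*Proof.* Choose $\varepsilon>0$ so that oriented site percolation on $\mathbb Z_{\ge0}^2$ with density $1-4\varepsilon$ has an infinite path from the origin with probability at least $1/2$. Choose $J\ge2$ with $(1-\varepsilon)^{J-1}\le\varepsilon$. Put $D=5J+5$ and $\eta=\varepsilon/(3D)$.

Declare the bonds of $\gamma_0$ open. This does not affect the event $\gamma_0\leftrightarrow\infty$, which becomes $0\leftrightarrow\infty$. For $v\in\mathbb Z^2$ let $b(v)=\Lambda_H((Hv,0))$, and let $B(v)$ be the set of bonds of $\Lambda_{2H}((Hv,0))$. The sets $B(v)$ and $B(v')$ are disjoint when $|v-v'|\ge5$.

*One step.* Let $E$ be a finite set of independent bonds containing $B(v)$ and the open path $\gamma_0$. Suppose the bonds of $B(v)$ are open with probability at least $p$; the other probabilities are arbitrary. For each lattice neighbour $v'$ of $v$,
$$P\big(0\leftrightarrow b(v)\text{ in }E,\ 0\not\leftrightarrow b(v')\text{ in }E\big)\le\eta.\tag{6}$$
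Indeed, let $\gamma$ run from $0$ to some $x\in b(v)$. The connected set $\gamma\cup\gamma_0$ has diameter at least $2H$, so it contains a path from $x$ to $\partial\Lambda_H(x)$. All bonds of $\Lambda_H(x)$ lie in $B(v)$. One quarter-face of $\Lambda_H(x)$ lies in $b(v')$: take the face in direction $v'-v$, and in each other coordinate the half pointing towards the centre of $b(v)$. Since $\gamma_0$ is open and meets $\gamma$, (5) gives $P(\gamma\not\leftrightarrow b(v'))\le\eta^3$. Now (I) gives (6).

*Exploration.* For $z\in\mathbb Z_{\ge0}^2$ and $e\in\{e_1,e_2\}$, the corridor from $z$ to $z+e$ consists of the points $Dz+se$, at positions $0\le s\le D$. Go through the sites $z$ in order of increasing $z_1+z_2$. A site is treated if it is the origin, or if a corridor leading to it has been declared ready. The treatment has two stages.

1. Reveal $B(v)$ for all remaining points $v$ of one ready corridor leading to $z$. For $z=0$, reveal $B(0)$. Let $E_z$ be the set of all bonds revealed so far.
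2. Take the two corridors leaving $z$ in turn. Write $w_s=Dz+se$ and
$$G_s=\{0\leftrightarrow b(w_s)\text{ in }E_z\cup B(w_1)\cup\dots\cup B(w_s)\}.$$
For $j=1,\dots,J-1$ in succession, reveal $B(w_1),\dots,B(w_{5j})$. If the conditional probability of $G_{5j+5}$ is then at least $1-\varepsilon$, stop and declare the corridor ready at position $t=5j+5$.

Call $z$ good if $G_0$ holds and both corridors become ready.

A point at position $5\le s\le D-5$ is at distance at least 5 from every other corridor, and stage 2 goes no further than position $D-10$. Two things therefore hold when the treatment of $z$ begins through a corridor ready at position $t$.

- The event $G_t$ of that corridor still has conditional probability at least $1-\varepsilon$. Its unrevealed bonds belong to positions between $6$ and $5J$, and none has been revealed since.
- No bond of $B(v)$ has been revealed for $v$ at positions $t,\dots,D$ of that corridor, or at positions $1,\dots,5J$ of the two outgoing corridors.

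Condition on the history at this moment, and apply (6) successively along these positions, at most $3D$ times in all. For $z=0$, start from the sure event $0\leftrightarrow b(0)$. It follows that $G_0,\dots,G_{5J}$ all hold, for both outgoing corridors, with conditional probability at least $1-2\varepsilon$.

Consider one outgoing corridor. Each round $j$ without a stop leaves $G_{5j+5}$ a conditional probability below $1-\varepsilon$, and the next round, if there is one, decides that event. So the probability that $G_{10},G_{15},\dots,G_{5J}$ all hold without a stop is at most $(1-\varepsilon)^{J-1}\le\varepsilon$.

A treated site is thus good with conditional probability at least $1-4\varepsilon$, and both successors of a good site are treated. By sequential coupling with oriented site percolation, infinitely many sites are good with probability at least $1/2$. Each good site $z$ satisfies $0\leftrightarrow b(Dz)$ inside the film. ∎

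Now fix $\lambda\ge2$ so large that Lemma 4 holds with $\zeta=\eta^3/2$ and, by (III), $W_{p_c}(n,\lambda n)\le1/4$ for all $n$. Put $\delta=(\eta^3/2)^{24}$ and define
$$L(p)=\min\{n\ge1:\ W_p(n,\lambda n)\ge1-\delta\}.$$
This length is non-increasing in $p$. It is finite for $p>p_c$, because a large cube then meets the infinite cluster with probability close to one.

Let $H=\lambda L(p)$. By symmetry and the Harris inequality, $\Lambda_{L(p)}$ fails to be joined in $\Lambda_H$ to a given quarter-face with probability at most $\delta^{1/24}=\eta^3/2$. Lemma 4 then gives (5). Hence **Lemma 5 applies with $H=\lambda L(p)$ for every $p>p_c$.**

*Comparison with the correlation length.*

**Lemma 6.** *For $p_c<p\le1/2$, $\;cL(p)\le\xi(p)\le CL(p)$.*

*Proof.* The upper bound adapts the slab argument of Chayes, Chayes and Newman [17]. Let $H=\lambda L(p)$. A path from $0$ to $\partial\Lambda_n$ crosses $m=\lfloor n/(4H+1)\rfloor$ disjoint parallel films of $4H+1$ layers. In each of them it contains a piece running from a vertex $x$ of the middle layer to $\partial\Lambda_{2H}(x)$. By Lemma 5, these pieces are joined to infinity within their own films independently, each with probability at least $1/2$.

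Apply (I) in $\Lambda_{n'}$ with $A=\partial\Lambda_n$ and $T=\partial\Lambda_{n'}$, and let $n'\to\infty$. This gives
$$P_p(0\leftrightarrow\partial\Lambda_n,\ 0\not\leftrightarrow\infty)\le2^{-m/3},$$
so $\xi(p)\le3(4H+1)/\log2$.

For the lower bound, an isolated straight open segment shows that $\xi(p)\ge c$. This settles the case $L(p)=1$. Otherwise put $r=L(p)-1$, so that $W_p(r,\lambda r)<1-\delta$. Let $x_j=(jr,0,0)$ and consider the tube $U=\bigcup_{j=0}^k\Lambda_{Kr}(x_j)$.

For $2\le j<k$, any path from $0$ to $\Lambda_r(x_j)$ contains a piece of diameter at least $r$ in $\Lambda_{2r}(x_j)$. By Lemma 3, this piece is joined in $U$ to the segment $[x_j,x_{j+1}]\subset\Lambda_r(x_{j+1})$ with probability at least $c_1$. Since $1-(1-c_1)^{1/3}\ge c_1/3$, (I) gives
$$P_p(0\leftrightarrow\Lambda_r(x_{j+1})\text{ in }U)\ge\frac{c_1}3\,P_p(0\leftrightarrow\Lambda_r(x_j)\text{ in }U).$$
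Therefore $P_p(0\leftrightarrow\Lambda_r(x_k)\text{ in }U)\ge p^r(c_1/3)^k$.

Let $\Sigma$ be the set of vertices at distance exactly $(\lambda+1)r$ from $U$. Cover it by at most $Ck$ cubes $\Lambda_r(y)$ with $y\in\Sigma$. By the Harris inequality, with probability at least $\delta^{Ck}$ none of these cubes is joined to the corresponding $\partial\Lambda_{\lambda r}(y)$. This event is independent of the bonds of $U$, and it forces the cluster of $0$ to be finite. Hence
$$P_p(0\leftrightarrow\partial\Lambda_{(k-1)r},\ 0\not\leftrightarrow\infty)\ge p^re^{-Ck}.$$
Letting $k\to\infty$ gives $\xi(p)\ge r/C\ge cL(p)$. ∎

*Proof of Theorem 1.* Fix an integer $M_2$ with $(1-\delta_\lambda)^{M_2}\le\delta/2$, and put $n=M_2h$. The layers $1,\dots,n$ form $M_2$ disjoint copies of $S_h$. At $p_c(h)$, Lemma 1 shows that each copy independently joins $\Lambda_n$ to $\partial\Lambda_{\lambda n}$ with probability at least $\delta_\lambda$. Thus
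$$W_{p_c(h)}(n,\lambda n)\ge1-\delta/2,\tag{7}$$
and $L(p_c(h))\le M_2h$.

At the same density, Lemma 5 gives an infinite cluster in a film of $4\lambda L(p_c(h))+1$ layers. The film $S_h$ has none (see [9], and [1] for $h=1$), so it is thinner. Therefore
$$\frac h{4\lambda}\le L(p_c(h))\le M_2h.\tag{8}$$
The monotonicity of $L$ and Lemma 6 now give (2).

The event $\Lambda_n\leftrightarrow\partial\Lambda_{\lambda n}$ has probability at most $1/4$ at $p_c$, and at least $3/4$ at $p_c(h)$ by (7). It is decided by exploring the clusters of $\partial\Lambda_n$ inside $\Lambda_{\lambda n}$. At $p_c$, a vertex at distance $j$ from $\partial\Lambda_n$ is reached with probability at most $\pi(j)$. By (1),
$$\mathcal R\le Cn^2\sum_{j=0}^{\lambda n}\pi(j)\le Ch^3\pi(h),$$
and Lemma 2 gives (3).

Finally, take $M=5\lambda M_2$. By (8), $L(p_c(Mh))>n$, so $W_{p_c(Mh)}(n,\lambda n)<1-\delta$. Compare this with (7), and apply Lemma 2 with the trivial bound $\mathcal R\le Ch^3$. This gives (4). ∎

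*Proof of Theorem 2.* We work at $p_c$ and use neither (III) nor Lemmas 3–6. Let $\pi_h(n)$ be the maximum, over $x\in S_h$, of the probability that $x$ is joined in $S_h$ to horizontal distance $n$. We first show that
$$\pi_h(n)\le\frac{Ch\log(n+1)}n\qquad(n\ge1).\tag{9}$$

Fix $r\ge h\ge2$ and put $f(y)=y_1+y_2+y_3$. Let $\rho$ be the probability that $0\leftrightarrow\partial\Lambda_r$ and that $f\le0$ on the whole cluster of $0$. We bound $\rho$ from both sides.

By (II), there is a fixed integer $C_1$ such that $R=r^{C_1}$ satisfies $\pi(R)\le\pi(2r)/2$. So with probability at least $\pi(2r)/2$, the cluster of $0$ meets $\partial\Lambda_{2r}$ and lies in $\Lambda_R$. A vertex $x$ maximizing $f$ on this cluster is then joined to $\partial\Lambda_r(x)$. By translation invariance and (II),
$$\rho\ge\frac{\pi(2r)}{2|\Lambda_R|}\ge r^{-C}.$$

On the other hand, let $\gamma\subset\Lambda_r$ be a path from $0$ to $\partial\Lambda_r$. It crosses $m=\lfloor r/h\rfloor\ge r/(2h)$ disjoint copies of $S_h$ orthogonal to some axis. In each copy it has a vertex $x$ on the layer where the maximum defining $\pi_h(4r)$ is attained.

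By reflection symmetry, with probability at least $\pi_h(4r)/4$ the vertex $x$ is joined, inside this copy and inside $\Lambda_{5r}$, to a vertex $y$ whose two in-plane displacements from $x$ are non-negative, one of them equal to $4r$. Then $f(y)\ge4r-3r>0$. The copies are independent. Applying (I) in $\Lambda_{5r}$ with $A=\partial\Lambda_r$ and $T=\{f>0\}$ gives
$$\rho\le\Big(1-\frac{\pi_h(4r)}4\Big)^{m/3}\le\exp\Big(-\frac{r\,\pi_h(4r)}{24h}\Big).$$
The two bounds give $\pi_h(4r)\le Ch(\log r)/r$. This proves (9) for $n\ge4h$ by monotonicity, and (9) is trivial for $n<4h$.

We now use the counting argument of van den Berg and Kesten [18]. A crossing from $V_n$ to $\partial V_{3n}$ passes through one of the $16nh$ vertices of $\partial V_{2n}$, and that vertex has two disjoint arms of horizontal length $n$. By the BK inequality and (9),
$$w_{p_c,h}(n,3n)\le16nh\,\pi_h(n)^2\le\frac{Ch^3\log^2(n+1)}n.$$
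Take $n=\lceil M_3h^3\log^2h\rceil$ with $M_3$ a large constant. The right side is then at most $\delta_3/2$ for all $h\ge2$. At $p_c(h)$ the same crossing has probability at least $\delta_3$, by Lemma 1.

The crossing is decided by exploring the clusters of $\partial V_{2n}$ inside $V_{3n}$. By (9), at $p_c$,
$$\mathcal R\le Cnh\Big(1+\sum_{j=1}^{2n}\pi_h(j)\Big)\le Cnh^2\log^2n\le Ch^5\log^4h.$$
Lemma 2 completes the proof. ∎

**Conclusion:**

Given the theorems of [12] and [13], a metal-dielectric film starts to conduct when its thickness is comparable to the bulk correlation length. The shift exponent of the threshold then exists exactly when $\nu$ does, and equals $1/\nu$. The results of [12] alone already give a power-law lower bound on the shift.

The ten layers found in [5] therefore do not mark the end of the crossover for the threshold. We have not proved that $\nu$ exists, and we make no claim about the fitted Lévy exponent of the currents or the fluctuation width defined from it.
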